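\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\SU}{\mathrm{SU}(2)}
\newcommand{\SLR}{\mathrm{SL}(2,\mathbb{R})}
\newcommand{\SLC}{\mathrm{SL}(2,\mathbb{C})}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\num}{num}
\DeclareMathOperator{\den}{den}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{innerthm}{Theorem}
\newenvironment{mythm}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\newtheorem{innercor}{Corollary}
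\newenvironment{mycor}[1]{\renewcommand\theinnercor{#1}\innercor}{\endinnercor}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\title[Tangle Sums and the Frohman--Klassen Conjecture]{Tangle Sums and the Frohman--Klassen Conjecture on Deformations of Abelian Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If an abelian $\SU$ representation of a knot group is a limit of irreducible representations, then it corresponds to a root of the Alexander polynomial. Frohman and Klassen conjectured the converse, which is known to hold at roots where the Levine--Tristram signature jumps. This article shows that the conjecture is false, already for a two-bridge knot, and that the signature criterion is sharp. Given any knot and a root on the unit circle at which its signature does not jump, we construct a knot with the same Alexander polynomial and the same local Seifert form at that root, for which the abelian representation is not a limit of irreducible representations into either $\SU$ or $\SLR$. Conversely, we show that a jump always produces irreducible representations into $\SLR$, as it does for $\SU$. The examples are obtained by extending Smith's description of the character variety of a tangle sum to meridians of nonzero trace.
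\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Given a knot $K$ in $S^3$ and an angle $\alpha\in(0,\pi)$, there is an abelian representation $\rho_\alpha$ of the knot group which sends every oriented meridian to $\diag(e^{i\alpha},e^{-i\alpha})$. This matrix lies in both real forms of $\SLC$, namely $\SU$ and $\mathrm{SU}(1,1)\cong\SLR$. We say that $\rho_\alpha$ \emph{deforms} in one of these groups if it is a limit of irreducible representations into that group. Such deformations are a basic way to produce irreducible representations from classical knot invariants. They have been applied to Property P in the case of $\SU$ \cite{FK}, and to the left-orderability of Dehn surgeries in the case of $\SLR$ \cite{CD,HZ}.

Klassen showed that $\rho_\alpha$ can deform in $\SU$ only if $e^{2i\alpha}$ is a root of the Alexander polynomial $\Delta_K$ \cite{Klassen}. In 1991 Frohman and Klassen proved the converse for simple roots, and the general case was left as a conjecture.

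\begin{conjecture}[\cite{FK}; see also the introduction of \cite{HK}]\label{con:FK}
If $\Delta_K(e^{2i\alpha})=0$, then $\rho_\alpha$ deforms in $\SU$.
\end{conjecture}

Herald \cite{Herald}, using gauge theory, and Heusener and Kroll \cite{HK}, using a Casson--Lin invariant, proved the conjecture at every root where the Levine--Tristram signature function $\sigma_K$ jumps. This includes all roots of odd multiplicity. For $\SLR$, deformations were found at simple roots by Heusener, Porti, and Su\'arez Peir\'o \cite{HPS}, and at roots of odd multiplicity by Liu \cite{Liu}. Dunfield and Rasmussen obtained irreducible $\SLR$ representations from a nonconstant signature function when the knot is small \cite{DR}. To our knowledge, Conjecture \ref{con:FK} has remained open at roots without a jump. Our first result is an explicit counterexample.

\begin{mythm}{\ref{thm:twobridge}}
The two-bridge knot with fraction $5041/858$ has Alexander polynomial $(18t-35+18t\inv)^2$. Its roots are the numbers $e^{2i\alpha}$ with $\sin^2\alpha=1/72$, and the corresponding representations $\rho_\alpha$ do not deform in $\SU$.
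\end{mythm}

The next goal is to determine how much of the conjecture survives. Near a root, the Hermitian Seifert form of $K$ is described by the orders to which its eigenvalues vanish and by the signs of their leading coefficients. We call this data the \emph{local type} of $K$ at the root (Definition \ref{def:type}). It determines the multiplicity of the root, the primary part of the complex Alexander module, and the signature jump. The following two theorems show that a local type forces a deformation exactly when its jump is nonzero.

\begin{mythm}{\ref{thm:jump}}
If $\sigma_K$ jumps at $e^{2i\alpha}$, then $\rho_\alpha$ deforms in both $\SU$ and $\SLR$.
\end{mythm}

\begin{mythm}{\ref{thm:main}}
Suppose that $e^{2i\alpha}$ is a root of $\Delta_K$ at which $\sigma_K$ does not jump. Then there is a knot $K'$, with the same Alexander polynomial as $K$ and the same local type at $e^{2i\alpha}$, for which $\rho_\alpha$ deforms in neither $\SU$ nor $\SLR$.
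\end{mythm}

The $\SU$ half of Theorem \ref{thm:jump} is the theorem of Herald and Heusener--Kroll. Our proof treats both groups at once. It shows in particular that every knot with a nonconstant signature function, small or not, has irreducible $\SLR$ representations. If only the Alexander polynomial is prescribed, then all roots can be handled by a single knot.

\begin{mycor}{\ref{cor:poly}}
Every Alexander polynomial of a knot is realized by a knot with the following property: at each root $e^{2i\alpha}$ of odd multiplicity $\rho_\alpha$ deforms in both $\SU$ and $\SLR$, and at each root $e^{2i\alpha}$ of even multiplicity it deforms in neither.
\end{mycor}

The constructions are based on an idea of Smith \cite[Section 3.2]{Smith}, who describes the traceless $\SU$ character variety of a tangle sum by cutting and pasting. In pillowcase coordinates $(\gamma,\theta)$, a sum corresponds to a fiber product over $\gamma$ in which the $\theta$-coordinates add, with additional gluings where $\gamma$ degenerates. We use the same description for meridians of nonzero trace, near the abelian representation. The new feature is that rotating a tangle no longer acts linearly on $(\gamma,\theta)$. As a result, the character variety of an arborescent tangle is typically a graph
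\[\theta=c_1\gamma+c_3\gamma^3+c_5\gamma^5+\cdots\]
in which $c_1$ is Conway's fraction of the tangle \cite{Conway}, the higher coefficients are not determined by $c_1$, and all coefficients are additive. We find one tangle with $c_1=0$ and $c_3\ne0$, and another with $c_1=c_3=0$ and $c_5\neq0$. Adding copies of them has the effect of a shearing holonomy perturbation, but produces an actual knot with unchanged Alexander polynomial.

Some other ingredients are also borrowed. The coordinate $\theta$ is the usual twist parameter \cite{Goldman}. The proof of Theorem \ref{thm:jump} uses an auxiliary parameter in the way that the Liapunov center theorem is deduced from Hopf bifurcation \cite{AY}. Theorem \ref{thm:main} has a counterpart in abstract bifurcation theory \cite{AF}, where the nonlinear terms can be chosen freely.

\section{Background}

\subsection{The Real Forms}

Throughout, $\Gamma$ is the group of matrices $\left[\begin{smallmatrix}p&q\\-\epsilon\bar q&\bar p\end{smallmatrix}\right]$ of determinant $1$, where $\epsilon=\pm1$. It is $\SU$ if $\epsilon=1$, and it is $\mathrm{SU}(1,1)$, which we identify with $\SLR$, if $\epsilon=-1$. We use the notation
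\[M_\alpha=\diag(e^{i\alpha},e^{-i\alpha}),\quad \omega=e^{2i\alpha},\quad z=2i\sin\alpha,\quad x=z^2,\quad \kappa=\tfrac16\cot^2\alpha .\]
Since $-1$ is never a root of the Alexander polynomial of a knot, all base angles $\alpha_0$ are taken in $(0,\pi)\setminus\{\frac\pi2\}$. The corresponding values of $\omega$ and $x$ are denoted $\omega_0$ and $x_0$. Note that $-4<x_0<0$, and that $\kappa>0$ at $\alpha_0$.

A conjugate of $M_\alpha$ in $\Gamma$ is a rotation through $2\alpha$ about a point of the sphere or of the hyperbolic plane. If $a$ and $b$ are two such conjugates with centers at distance $\ell$, then $2-\tr(ab\inv)$ equals $2\sin^2\alpha\,(1-\cos\ell)$ or $2\sin^2\alpha\,(1-\cosh\ell)$, respectively. Thus
\begin{equation}\label{eq:sign}
\epsilon\,(2-\tr(ab\inv))\ge0,\quad\text{with equality only if }a=b.
\end{equation}

\begin{lemma}\label{lem:connsum}
Whether $\rho_\alpha$ deforms in $\Gamma$ is unchanged by reversing or mirroring the knot. If $\rho_\alpha$ does not deform in $\Gamma$ for either $K_1$ or $K_2$, then it does not deform in $\Gamma$ for $K_1\#K_2$.
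\end{lemma}

\begin{proof}
Reversing and mirroring preserve the knot group and preserve the meridian up to inversion. Conjugation by $\left[\begin{smallmatrix}0&i\\i&0\end{smallmatrix}\right]$ preserves $\Gamma$ and inverts $M_\alpha$, which gives the first claim.

An element of $\Gamma$ which shares an eigenvector with $M_\alpha$ is diagonal. So a reducible representation of a knot group into $\Gamma$ near $\rho_\alpha$ is abelian, and its image is generated by the image of a meridian. The group of $K_1\#K_2$ is generated by the groups of $K_1$ and $K_2$, which share a meridian. This gives the second claim.
\end{proof}

\subsection{Signatures and Local Types}

Let $V$ be a Seifert matrix for $K$, and let
\[H(\alpha)=(1-\omega)V+(1-\bar\omega)V^T.\]
The signature of this Hermitian matrix is $\sigma_K(\omega)$. By Rellich's theorem, $H(\alpha)$ is diagonalized near $\alpha_0$ by an analytic family of unitary matrices. Each eigenvalue which vanishes at $\alpha_0$ therefore has the form $e_j(\alpha-\alpha_0)^{k_j}f_j(\alpha)$, where $e_j=\pm1$, $k_j\ge1$, and $f_j(\alpha_0)>0$.

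\begin{definition}\label{def:type}
The \emph{local type} of $K$ at $\omega_0$ is the multiset of pairs $(k_j,e_j)$. The numbers $k_j$ are its \emph{exponents}.
\end{definition}

The local type does not depend on $V$. It is equivalent to the isometry class of the corresponding primary part of the real Blanchfield form; compare \cite{Levine}. Connected sum takes the union of local types, and mirroring changes every sign $e_j$. Let $\mathcal O$ be the localization of $\C[t]$ at $t=\omega_0$. Since $H(\alpha)=(\bar\omega-1)(\omega V-V^T)$, the Alexander module of $K$ over $\mathcal O$ is $\bigoplus_j\mathcal O/(t-\omega_0)^{k_j}$. In particular, $\omega_0$ is a root of multiplicity $\sum k_j$. The \emph{jump} of $\sigma_K$ at $\omega_0$ is the difference of its one-sided limits, which is
\begin{equation}\label{eq:jump}
2\sum_{k_j\text{ odd}}e_j .
\end{equation}

\subsection{Tangles}

A \emph{tangle} is a pair of arcs in a ball, given by a diagram with ends at NW, SW, NE, and SE. It is oriented so that it enters at NW and SE and leaves at NE and SW. Let $a$, $b$, $c$, and $d$ be the Wirtinger generators at NW, SW, NE, and SE, respectively. The boundary sphere gives the relation
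\[g:=ab\inv=cd\inv.\]

The \emph{sum} $T_1+T_2$ joins the right ends of $T_1$ to the left ends of $T_2$, and $nT$ denotes the sum of $n$ copies of $T$. The \emph{rotation} $\rot T$ is obtained by a counterclockwise quarter turn followed by reversing both arcs. Its boundary generators are
\begin{equation}\label{eq:rotgens}
(a',b',c',d')=(c\inv,a\inv,d\inv,b\inv).
\end{equation}
The mirror image $\ol T$ is obtained by changing every crossing. For $n\in\Z$, let $[n]$ be the tangle of two horizontal strands with $n$ full twists. The handedness is chosen so that $c=g^nag^{-n}$ and $d=g^nbg^{-n}$.

The closure $\num(T)$ joins NW to NE and SW to SE, while $\den(T)$ joins NW to SW and NE to SE. Let $N_T(z)$ and $D_T(z)$ be their Conway polynomials, and call $(N_T,D_T)$ the \emph{Conway pair} of $T$. Recall that $\Delta_K(t)=\nabla_K(t^{1/2}-t^{-1/2})$, and that the Conway polynomial $\nabla_K$ of a knot is an integer polynomial in $x=z^2$ with constant term $1$. The tangle $[n]$ has Conway pair $(\pm nz,1)$, with a sign independent of $n$. Replacing $z$ by $-z$ does not affect knots, so we take this sign to be positive. Conway's formulas \cite{Conway} are
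\begin{equation}\label{eq:conway}
N_{T_1+T_2}=N_{T_1}D_{T_2}+D_{T_1}N_{T_2},\qquad D_{T_1+T_2}=D_{T_1}D_{T_2}.
\end{equation}
Rotation exchanges $N_T$ and $D_T$, and mirroring replaces $z$ by $-z$. A link is a knot exactly when its Conway polynomial is nonzero at $z=0$. Every sum formed below has $(N_T(0),D_T(0))\ne(0,0)$, and so has no closed components.

\begin{definition}
A tangle $T$ is \emph{regular} at $\alpha_0$ if $D_T(2i\sin\alpha_0)\ne0$.
\end{definition}

Let $\mathcal A(T)$ be the $\mathcal O$-module generated by the arcs of the diagram, with the usual Alexander relation at each crossing. The boundary relation gives $a-b=c-d$ in $\mathcal A(T)$. The Alexander module of a link is obtained in the same way from a link diagram, after setting one arc equal to zero.

\begin{lemma}\label{lem:module}
If $T$ is regular at $\alpha_0$, then $\mathcal A(T)$ is free with basis $a,b$, and the Alexander module of $\num(T)$ over $\mathcal O$ is cyclic. If in addition $N_T=0$, then replacing $T$ by $[0]$ in any knot does not change the Alexander module over $\mathcal O$. The same holds with $\omega_0\inv$ in place of $\omega_0$.
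\end{lemma}

\begin{proof}
Since $a=b=0$ implies $c=d$, the quotient $\mathcal A(T)/(a,b)$ is the Alexander module of $\den(T)$. It vanishes by regularity, so $a$ and $b$ generate $\mathcal A(T)$. The diagram has two more arcs than crossings, so $\mathcal A(T)$ has rank at least two, and $a,b$ is a basis.

There is a homomorphism $\mathcal A(T)\to\mathcal O$ sending each arc to $1$. Hence $c=a+f(b-a)$ for some $f\in\mathcal O$, and the Alexander module of $\num(T)$ is $\mathcal O/(f)$. If $N_T=0$, then $f=0$. In that case $c=a$ and $d=b$, exactly as for $[0]$. Finally, the roots of the Alexander polynomial of $\den(T)$ are symmetric under inversion.
\end{proof}

\section{Character Varieties of Tangles}

\subsection{Pillowcase Coordinates}

Fix $\alpha_0$. Call a representation of the group of a tangle into $\SLC$ \emph{nearly abelian} if all Wirtinger generators are sent close to $M_{\alpha_0}$ and have the same trace $2\cos\alpha$. Here $\alpha$ is a complex number close to $\alpha_0$. We use the same letter for a generator and for its image. A nearly abelian representation of $T$ gives one of $\rot T$ after the conjugation used in Lemma \ref{lem:connsum}.

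Write $\tr g=2\cos\gamma$ with $\gamma\in\C$ small, and let $v=\gamma^2$. For a representation into $\Gamma$, Equation \ref{eq:sign} says that $\epsilon v\ge0$, with equality only if $a=b$.

Suppose that $v\ne0$, and conjugate so that $g=\diag(e^{i\gamma},e^{-i\gamma})$. The equations $\tr a=\tr(g\inv a)=2\cos\alpha$ show that the diagonal entries of $a$ are $e^{\pm i\gamma/2}\cos\alpha/\cos(\gamma/2)$. So the product of its off-diagonal entries is $-R$, where
\[R=1-\frac{\cos^2\alpha}{\cos^2(\gamma/2)}\]
is close to $\sin^2\alpha_0$. The same is true of $c$. Hence there is $h=\diag(e^{i\theta},e^{-i\theta})$, unique up to sign, with $c=hah\inv$ and $d=hbh\inv$. Multiplying matrices gives
\begin{gather}
\tr(c\inv a)=2-4R\sin^2\theta,\label{eq:tr1}\\
J:=\tr(ad\inv)-\tr(cb\inv)=4R\sin2\theta\sin\gamma.\label{eq:tr2}
\end{gather}
By Equation \ref{eq:tr1}, the sign of $h$ can be chosen so that $\theta$ is small. The pair $(\gamma,\theta)$ is then well defined up to an overall sign, and $\theta=0$ exactly when $c=a$.

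The first part of the next lemma is the analogue of the fiber product description in \cite{Smith}.

\begin{lemma}\label{lem:exact}
The following hold for nearly abelian representations with $\gamma\neq0$.
\begin{enumerate}
\item If a representation of $T_1+T_2$ has coordinates $(\gamma,\theta)$, then its restrictions to the summands have coordinates $(\gamma,\theta_1)$ and $(\gamma,\theta_2)$ with $\theta=\theta_1+\theta_2$.
\item If a representation has coordinates $(\gamma,\theta)$ on $T$ and first coordinate $\gamma'$ on $\rot T$, then
\begin{equation}\label{eq:R1}
\sin^2(\gamma'/2)\cos^2(\gamma/2)=\sin^2\theta\,\big(\sin^2\alpha-\sin^2(\gamma/2)\big).
\end{equation}
If $\gamma'\ne0$ and $\theta'$ is the second coordinate on $\rot T$, then the same equation holds with $(\gamma,\theta)$ and $(\gamma',\theta')$ exchanged, and
\begin{equation}\label{eq:R2}
\tan\theta'\tan(\gamma'/2)=-\tan\theta\tan(\gamma/2).
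\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
In a sum, the element $g$ is common to both summands and the diagonal matrices $h$ multiply. This proves (1).

By Equation \ref{eq:rotgens}, $a'(b')\inv=c\inv a$ and $(c')\inv a'=g\inv$. So Equation \ref{eq:R1} and its counterpart are Equation \ref{eq:tr1} for $T$ and for $\rot T$. Substituting $R\sin^2\theta=\sin^2(\gamma'/2)$ in Equation \ref{eq:tr2} gives
\[J=16\sin^2(\gamma/2)\sin^2(\gamma'/2)\cot\theta\cot(\gamma/2).\]
Equation \ref{eq:rotgens} also shows that rotation changes the sign of $J$, which gives Equation \ref{eq:R2}.
\end{proof}

\begin{remark}
At $\alpha=\frac\pi2$, the pair $(\gamma,2\theta)$ gives the pillowcase coordinates of \cite{Smith} up to sign conventions, and Equations \ref{eq:R1} and \ref{eq:R2} describe a linear map. At other angles they do not.
\end{remark}

\subsection{Regular Tangles}

\begin{lemma}\label{lem:regular}
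Let $T$ be regular at $\alpha_0$.
\begin{enumerate}
\item Every pair $(a,b)$ of matrices close to $M_{\alpha_0}$ with equal traces extends to a unique nearly abelian representation. If $a=b$, this representation is abelian.
\item There is a holomorphic function $\nu_T(\alpha,v)$, defined near $(\alpha_0,0)$, such that $\theta=\gamma\,\nu_T(\alpha,\gamma^2)$ for every nearly abelian representation with $\gamma\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The two off-diagonal entries are coordinates on the conjugacy class of $M_\alpha$ near $M_\alpha$. In these coordinates, the Wirtinger relations together with prescribed values of $a$ and $b$ form a square holomorphic system. Its linearization at $\rho_{\alpha_0}$ is the direct sum of the presentation matrices of $\mathcal A(T)/(a,b)$ at $t=\omega_0$ and $t=\omega_0\inv$. These are invertible by Lemma \ref{lem:module}. So the implicit function theorem gives a unique solution, which is holomorphic in $\alpha$, $a$, and $b$. If $a=b$, the constant assignment is a solution. This proves (1).

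After conjugating by a matrix close to the identity, we may assume that
\[a=\begin{bmatrix}e^{i\alpha}&s\\0&e^{-i\alpha}\end{bmatrix},\qquad b=\begin{bmatrix}e^{i\alpha}&0\\s'&e^{-i\alpha}\end{bmatrix},\qquad \tr g=2-ss'.\]
The function $J$ is holomorphic in $(\alpha,s,s')$ and vanishes when $s=s'=0$. By uniqueness, it is invariant under $(s,s')\mapsto(\zeta s,\zeta\inv s')$ for $|\zeta|=1$. Therefore $J$ is a holomorphic function of $\alpha$ and $ss'$, hence of $\alpha$ and $v$, and it is divisible by $v$. By Equation \ref{eq:tr2}, $\sin(2\theta)/\gamma$ is holomorphic in $(\alpha,v)$, and so is $\theta/\gamma$.
\end{proof}

\begin{definition}
For a regular tangle $T$, define functions $F_T$ and $G_T$ of $\alpha$ by
\[\nu_T=F_T+\kappa\,G_T\,v+O(v^2).\]
\end{definition}

\begin{corollary}\label{cor:closure}
Suppose that $T$ is regular at $\alpha_0$, that $\num(T)$ is a knot, and that $\rho_{\alpha_0}$ deforms in $\Gamma$ for this knot. Then $\nu_T$ has real zeros $(\alpha,v)$ with $\epsilon v>0$ arbitrarily close to $(\alpha_0,0)$.
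\end{corollary}

\begin{proof}
An irreducible representation near $\rho_{\alpha_0}$ has $a\ne b$ by Lemma \ref{lem:regular}, so $\epsilon v>0$. It has $c=a$, so $\theta=0$.
\end{proof}

Let $\mathcal B$ be the smallest class of tangles which contains every $[n]$, is closed under sums without closed components, and contains $\rot T$ whenever it contains $T$ and $N_T\neq0$. Every $T\in\mathcal B$ has $D_T\ne0$, so it is regular at all but finitely many angles.

\begin{proposition}\label{prop:calculus}
For $T\in\mathcal B$, the functions $F_T$ and $G_T$ are rational functions of $x$, and $F_T=N_T/(zD_T)$. They are determined by the rules $\nu_{[n]}=n$, $\nu_{T_1+T_2}=\nu_{T_1}+\nu_{T_2}$, and
\begin{equation}\label{eq:rule}
F_{\rot T}=\frac1{xF_T},\qquad G_{\rot T}=F_{\rot T}-xF_{\rot T}^3+x^2F_{\rot T}^4\,G_T.
\end{equation}
Furthermore, $\nu_{\ol T}=-\nu_T$.
\end{proposition}

\begin{proof}
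We use induction on the construction of $T$. The Taylor coefficients of $\nu_T$ in $v$ are continuous wherever $T$ is regular. So it suffices to work at angles where every tangle in the construction is regular. The rule for $[n]$ holds because $h=g^n$, and the rule for sums is Lemma \ref{lem:exact}(1). Both agree with the formula for $F_T$, by Equation \ref{eq:conway}.

Suppose that $T$ and $\rot T$ are both regular, so that $F_T\ne0$. Write $\nu=\theta/\gamma$, $v'=(\gamma')^2$, and $\nu'=\theta'/\gamma'$. Equations \ref{eq:R1} and \ref{eq:R2} determine $v'/v$ and $\nu'$ as holomorphic functions of $(v,\nu)$ near $(0,F_T)$, with
\begin{equation}\label{eq:leading}
v'/v=-x\nu^2+O(v),\qquad \nu'=\frac1{x\nu}+O(v).
\end{equation}
In particular, $\theta^2=-v'/x+O(v^2)$ and $(\theta')^2=-v/x+O(v^2)$. Using these and the identity $\frac14+\frac1x=-\frac32\kappa$, the expansions of the two equations to the next order are
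\begin{align*}
v'&=-x\nu^2v\left(1+\frac{v'}{12}+\frac v4-\frac{\theta^2}3+\frac vx+O(v^2)\right)\\
&=-x\nu^2v\left(1-\frac\kappa2(3v+v')+O(v^2)\right),\\
\nu'v'&=-\nu v\left(1+\frac{\theta^2-(\theta')^2}3+\frac{v-v'}{12}+O(v^2)\right)\\
&=-\nu v\left(1-\frac\kappa2(v-v')+O(v^2)\right).
\end{align*}
Dividing the second by the first gives
\[x\nu\nu'=1+\kappa(v+v')+O(v^2).\]
Substituting $\nu=F_T+\kappa G_Tv+O(v^2)$ and $v=-xF_{\rot T}^2v'+O(v^2)$ gives Equation \ref{eq:rule}. This again agrees with the formula for $F$, since rotation exchanges $N_T$ and $D_T$.

The tangle $\ol T$ is constructed in the same way as $T$, with each $[n]$ replaced by $[-n]$. Equations \ref{eq:R1} and \ref{eq:R2} are unchanged when $\theta$ and $\theta'$ both change sign, so the last claim follows from the same induction.
\end{proof}

\subsection{Shearing Tangles}

For $B\in\mathcal B$ with Conway pair $(zP,1)$, where $P\in\Z[x]$ is nonzero, define
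\[\Phi(B)=\rot\Big(\rot[1]+\rot\big([-1]+\rot B\big)\Big).\]
The two summands inside the outer rotation have Conway pairs $(1,z)$ and $(zP,1-xP)$. Their sum has pair $(1,z(1-xP))$, and so $\Phi(B)$ has pair $(z(1-xP),1)$.

\begin{proposition}\label{prop:shear}
The tangles
\begin{align*}
S_3&=\Phi([1])+\Phi([-1])+[-2],\\
S_5&=\rot(\rot[1]+S_3)+\rot(\rot[1]+\ol{S_3})+[-2]
\end{align*}
both have Conway pair $(0,1)$. Setting $\delta=-12\kappa x^2$, we have
\[\nu_{S_3}=\delta v+O(v^2),\qquad \nu_{S_5}=6x^4\delta^2v^2+O(v^3).\]
\end{proposition}

\begin{proof}
The Conway pairs follow from Equation \ref{eq:conway}. Let $e=\pm1$ and $u=1-ex$. Proposition \ref{prop:calculus} gives the following values.
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|c|c}
T&F_T&G_T\\\hline
\rot[e]&e/x&e(x-1)/x^2\\
\rot([-1]+\rot[e])&e/u&e(u^3-xu+x-1)/u^4\\
\Phi([e])&u&u-xu^3+(x-1)u^4+ex^2(u^3-xu+x-1)
\end{array}
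\]
Since $-xu^3+xu^4+ex^2u^3=0$, the last entry equals
\[u-u^4+x^4-ex^2=-6x^2+e(3x-x^2+4x^3).\]
Adding the two cases gives $F_{S_3}=0$ and $G_{S_3}=-12x^2$.

Next consider the tangles $\rot[1]+\ol{S_3}$, $\rot[1]$, and $\rot[1]+S_3$. They have $\nu=\nu_{\rot[1]}+j\nu_{S_3}$ for $j=-1,0,1$, respectively. Let $(v',\nu')$ be the coordinates after rotation, and put
\[s=x\delta jv,\qquad s'=-x^2\delta jv'=-xs\,v'/v.\]
Then $\nu$ is a holomorphic function of $(v,s)$ which does not depend on $j$, and it equals $(1+s)/x$ on the line $v=0$. Consequently $v'/v$, $\nu'$, and $s'$ are also holomorphic functions of $(v,s)$. By Equation \ref{eq:leading}, on the line $v=0$ we have
\[s'=s(1+s)^2,\qquad\nu'=\frac1{1+s}.\]
So $(v,s)\mapsto(v',s')$ is invertible near the origin, and $\nu'=f(v',s')$ for a holomorphic function $f$, independent of $j$, with
\[f(0,s')=1-s'+3(s')^2+\cdots.\]
Since $\rot\rot[1]=[1]$, we have $f(v',0)=1$. Evaluating at $s'=-x^2\delta v'$ gives
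\[\nu_{S_5}(\alpha,v')=f(v',s')+f(v',-s')-2f(v',0)=6x^4\delta^2(v')^2+O((v')^3).\qedhere\]
\end{proof}

We also need tangles with prescribed Conway pairs. For $P\in\Z[x]$, define $\langle P\rangle$ by induction on the degree. Let $\langle n\rangle=[n]$ for $n\in\Z$, and let $\langle n+xQ\rangle=[n-1]+\Phi(\langle-Q\rangle)$ for $Q\neq0$. Then $\langle P\rangle$ has Conway pair $(zP,1)$. For $q\in\Z[x]$ with $q(0)=1$, define
\[A(q)=\langle(q-1)/x\rangle+\rot[1].\]
This tangle has Conway pair $(q,z)$. So it is regular at every $\alpha_0$, and $F_{A(q)}=q/x$.

The last construction of this section makes $G$ small near a multiple zero of $F$.

\begin{lemma}\label{lem:W}
Let $p\in\Z[x]$ satisfy $p(0)=1$ and $p(x_0)=0$, and let $k\ge0$ and $m\ge1$. Then
\[W_{k,m}=\rot\big(\rot A(p^m)+A(p^k)\big)+\ol{A(p^m)}\]
is regular at $\alpha_0$ and has $N_{W_{k,m}}=p^{k+2m}$. Near $x_0$,
\[F_{W_{k,m}}=-\frac{p^{k+2m}}{x(x+p^{k+m})},\qquad G_{W_{k,m}}=O(|p|^m).\]
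\end{lemma}

\begin{proof}
Let $Y$ be the first summand. Its Conway pair is $(zp^m,\,x+p^{k+m})$, and that of the second summand is $(p^m,-z)$. So $W_{k,m}$ has pair $(p^{k+2m},\,-z(x+p^{k+m}))$, which gives everything except the estimate on $G$. Applying Equation \ref{eq:rule} twice,
\[G_Y=F_Y-xF_Y^3+x^2F_Y^4\left(p^{-m}-xp^{-3m}+x^2p^{-4m}G_{A(p^m)}+G_{A(p^k)}\right).\]
Here $F_Y=p^m/(x+p^{k+m})$, and $G_{A(p^m)}$ and $G_{A(p^k)}$ are bounded near $x_0$. Hence
\[G_Y=\left(\frac{x}{x+p^{k+m}}\right)^4G_{A(p^m)}+O(|p|^m)=G_{A(p^m)}+O(|p|^m).\]
The second summand contributes $-G_{A(p^m)}$, which finishes the proof.
\end{proof}

\section{Deformations at a Signature Jump}

\begin{theorem}\label{thm:jump}
If $\sigma_K$ jumps at $e^{2i\alpha_0}$, then $\rho_{\alpha_0}$ deforms in both $\SU$ and $\SLR$.
\end{theorem}

\begin{proof}
\noindent\textbf{Step 1:} The equations.

Let $\Sigma$ be a surface obtained from Seifert's algorithm, so that its complement has a free fundamental group. Choose a free basis $e_1,\dots,e_n$ of $\pi_1(\Sigma)$ in which the boundary is $\prod_j[e_{2j-1},e_{2j}]$. The push-offs $e_j^\pm$ are words in a free basis $s_1,\dots,s_n$ of the group of the complement. As in \cite{Lin}, the knot group is
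\[\langle\mu,s_1,\dots,s_n\mid\mu e_j^+\mu\inv=e_j^-\rangle,\]
and in the free group on the $s_j$ we have
\begin{equation}\label{eq:boundary}
\prod_j[e^+_{2j-1},e^+_{2j}]=\prod_j[e^-_{2j-1},e^-_{2j}].
\end{equation}
The $s_j$ can be chosen so that the matrices of exponent sums of the $e_j^+$ and the $e_j^-$ are $V$ and $V^T$, where $V$ is a Seifert matrix. Up to sign, $\Omega=V-V^T$ is the standard symplectic matrix.

Give a neighborhood of the identity in $\Gamma$ the coordinates
\[(u,w)\mapsto\exp\begin{bmatrix}iu&w\\-\epsilon\bar w&-iu\end{bmatrix},\qquad u\in\R,\ w\in\C.\]
Conjugation by $M_\alpha$ fixes $u$ and multiplies $w$ by $\omega$. Send $\mu$ to $M_\alpha$, and let $(u,w)\in\R^n\times\C^n$ be the coordinates of the images of the $s_j$. Let $(u^\pm,w^\pm)$ be the resulting coordinates of the $e_j^\pm$. The relations become
\[u^+=u^-,\qquad\omega w^+=w^-.\]

The linear part of $u^+-u^-$ is $\Omega u$. So the first equation has a unique small solution $u=u(w)=O(|w|^2)$, and this solution is invariant under multiplying $w$ by a unit complex number. After substituting it, we have $w^+=Vw+O(|w|^3)$ and $w^-=V^Tw+O(|w|^3)$. The remaining equation is the vanishing of the $\mathrm U(1)$-equivariant map
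\[E(\alpha,w):=(\bar\omega-1)(\omega w^+-w^-)=H(\alpha)w+O(|w|^3).\]
A small solution with $w\ne0$ is irreducible, because some $s_j$ is then sent to an element of $\Gamma$ which is not diagonal.

\medskip
\noindent\textbf{Step 2:} Solving with an auxiliary parameter.

Let $\mathbb D$ be a small closed disk about $(\alpha_0,0)$ in a plane with coordinates $(\alpha,\lambda)$. We claim that for every sufficiently small $r>0$, the equation
\begin{equation}\label{eq:aux}
E(\alpha,w)+i\lambda w=0
\end{equation}
has a solution with $(\alpha,\lambda)\in\mathbb D$ and $|w|=r$.

After dividing by $r$, the left side is a section of the rank $n$ complex vector bundle $(S^{2n-1}\times\C^n)/\mathrm U(1)$, pulled back to the $2n$-manifold $\C P^{n-1}\times\mathbb D$. As $r\to0$, it converges uniformly to the section given by the matrices $H(\alpha)+i\lambda$. These matrices are invertible on $\partial\mathbb D$. So it suffices to show that the limiting section has nonzero relative Euler number.

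This number depends only on the homotopy class of the loop $\partial\mathbb D\to\mathrm{GL}(n,\C)$. We may therefore replace the matrices by $\diag(f,1,\dots,1)$, where $f=\det(H(\alpha)+i\lambda)$. All zeros of the new section lie in the affine chart $w_1=1$, where the section is $(f,w_2,\dots,w_n)$. Hence, up to sign, the Euler number is the winding number of $f$ on $\partial\mathbb D$. Now $f$ is the product of the functions $\eta_j(\alpha)+i\lambda$, where the $\eta_j$ are the eigenvalues of $H$. Such a factor has winding number $1$, $-1$, or $0$ according to whether $\eta_j$ crosses zero upward, crosses it downward, or does not change sign. So the winding number of $f$ is half of the jump, which proves the claim.

\medskip
\noindent\textbf{Step 3:} The auxiliary parameter vanishes.

For an $n$-tuple of elements of $\Gamma$ near the identity, let $\Psi$ be the $u$-coordinate of the product of commutators appearing in Equation \ref{eq:boundary}. As a function of the coordinates $(u,w)$ of the tuple, $\Psi$ is $\mathrm U(1)$-invariant and equals $\pm i\,w^*\Omega w$ up to terms of order three. Take a solution of Equation \ref{eq:aux}. Since $u^+=u^-$, Equation \ref{eq:boundary} gives
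\[\Psi(u^-,w^-+\xi)=\Psi(u^-,w^-),\quad\text{where }\xi=\omega w^+-w^-=\frac{-i\lambda w}{\bar\omega-1}.\]
Taylor's theorem then gives
\[\operatorname{Re}\big(i\,(w^-)^*\Omega\,\xi\big)=O\big(|\xi|(|\xi|+r^2)\big)=O\big(|\lambda|r^2(|\lambda|+r)\big).\]
On the other hand,
\[(\bar\omega-1)w^-=w^+-w^--\bar\omega\xi=\Omega w+O(r^3+|\lambda|r).\]
Substituting this and using $\Omega^T\Omega=I$, we obtain
\[\frac{\lambda r^2}{|\omega-1|^2}=O\big(|\lambda|r^2(|\lambda|+r)\big).\]
If $\mathbb D$ and $r$ are small enough, this forces $\lambda=0$. The solution is then an irreducible representation into $\Gamma$. Shrinking $\mathbb D$ and $r$ gives such representations converging to $\rho_{\alpha_0}$.
\end{proof}

\section{Knots Without Deformations}

In the next two subsections, $p\in\Z[x]$ is an irreducible polynomial with $p(0)=1$. Since $x=t-2+t\inv$ is a local coordinate near $t=\omega_0$, a root $x_0$ of $p$ corresponds to a simple root $\omega_0$ of $p(t-2+t\inv)$.

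\subsection{Even Exponents}

\begin{proposition}\label{prop:even}
Let $m\ge1$. For sufficiently large $n$, the knot
\[K=\num(W_{0,m}+n\ol{S_5})\]
has Conway polynomial $p^{2m}$, and the following hold at every $\alpha_0$ with $p(x_0)=0$. The local type of $K$ has the single exponent $2m$, and $\rho_{\alpha_0}$ deforms in neither $\SU$ nor $\SLR$.
\end{proposition}

\begin{proof}
Let $W=W_{0,m}$ and $T=W+n\ol{S_5}$. The tangles $T$ and $W$ have the same Conway pair. So $T$ is regular at $\alpha_0$ and $\nabla_K=p^{2m}$, and there is a single exponent by Lemma \ref{lem:module}.

By Lemma \ref{lem:W}, there are constants $C_1,C_2>0$ such that $F_W\le-C_1p^{2m}$ and $|\kappa G_W|\le C_2|p|^m$ for real $\alpha$ near $\alpha_0$. Completing the square gives a constant $C_3$ such that $\nu_W\le C_3v^2$ for real $(\alpha,v)$ near $(\alpha_0,0)$. Then by Proposition \ref{prop:shear},
\[\nu_T\le(C_3-6nx^4\delta^2)\,v^2+O(|v|^3).\]
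The constant $C_3$ does not depend on $n$. So for large $n$, the function $\nu_T$ is negative at all real points near $(\alpha_0,0)$ with $v\ne0$, and Corollary \ref{cor:closure} applies. Since $p$ has finitely many roots, one value of $n$ works for all of them.
\end{proof}

\subsection{Pairs of Odd Exponents}

A knot with a single odd exponent has deformations by Theorem \ref{thm:jump}, and they persist in any connected sum. Odd exponents must therefore be treated in pairs. We start from a connected sum and let the two summands interact through a third tangle.

Let $k\le l$ be odd positive integers, and put $m=(l-k)/2$. Define
\[B_1=\ol{A(p^k)},\qquad B_2=\begin{cases}A(p^k)&\text{if }m=0,\\W_{k,m}&\text{if }m>0,\end{cases}\]
and write $F_j=F_{B_j}$ and $G_j=G_{B_j}$. Fix $\alpha_0$ with $p(x_0)=0$. For real $\alpha$ near $\alpha_0$, there are a function $r=r(\alpha)\in[0,1]$ and a constant $C_0$ such that
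\begin{equation}\label{eq:ratio}
F_2=-r^2F_1,\qquad|G_1|\le C_0,\qquad|G_2|\le C_0\,r.
\end{equation}
If $m=0$, take $r=1$. If $m>0$, take $r^2=-p^{2m}/(x+p^{k+m})$, which is nonnegative because $x_0<0$, and apply Lemma \ref{lem:W}. For $n\ge1$, define
\begin{gather*}
U_1=B_1+nS_3,\qquad U_2=B_2+nS_3,\qquad U_3=n\ol{S_3},\\
K_n=\num(\rot U_1+\rot U_2+\rot U_3).
\end{gather*}
Each $U_j$ is regular at $\alpha_0$. Since $\rot U_3$ has Conway pair $(1,0)$, Equation \ref{eq:conway} shows that $K_n$ is a knot with Conway polynomial $p^{k+l}$.

Given a representation of the group of $K_n$ near $\rho_{\alpha_0}$, let $v_j=\gamma_j^2$ be the first coordinate of its restriction to $U_j$, and let $\nu_j=\nu_{U_j}(\alpha,v_j)$. Setting $C=12nx^2$, Proposition \ref{prop:shear} gives
\begin{equation}\label{eq:nus}
\begin{aligned}
\nu_j&=F_j+\kappa(G_j-C)v_j+O(v_j^2)\quad\text{for }j=1,2,\\
\nu_3&=\kappa Cv_3+O(v_3^2).
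\end{aligned}
\end{equation}
In the rest of this subsection, implied constants may depend on $n$ but not on the representation.

\begin{lemma}\label{lem:ys}
For each irreducible representation of the group of $K_n$ into $\Gamma$ sufficiently close to $\rho_{\alpha_0}$, there are small real numbers $y_1,y_2,y_3$, not all zero, such that
\[y_1+y_2+y_3=0,\qquad v_j=\epsilon y_j^2\,(1+O(Y^2)),\qquad\nu_jy_j=\nu_3y_3\,(1+O(Y^2)).\]
Here $Y=(y_1^2+y_2^2)^{1/2}$, and $Y\to0$ as the representation approaches $\rho_{\alpha_0}$.
\end{lemma}

\begin{proof}
The three summands $\rot U_j$ have a common first coordinate $\gamma$.

\medskip
\noindent\textbf{Case 1:} $\gamma\ne0$.

No restriction to $U_j$ is abelian, so each $v_j$ is nonzero by Equation \ref{eq:sign} and Lemma \ref{lem:regular}. Let $(\gamma,\theta_j')$ be the coordinates on $\rot U_j$. Since the representation extends over the closure, Lemma \ref{lem:exact}(1) gives $\theta'_1+\theta'_2+\theta'_3=0$. By Lemma \ref{lem:exact}(2),
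\[\sin^2(\gamma_j/2)\cos^2(\gamma/2)=\sin^2\theta_j'\,\big(\sin^2\alpha-\sin^2(\gamma/2)\big).\]
So $(\theta_j')^2$ is real and has the same sign $\epsilon$ as $v_j$. Fix a square root of $\epsilon$ and put $y_j=2\theta'_j\sin\alpha/\sqrt\epsilon$. These numbers are real, nonzero, and sum to zero, and
\[v_j=\epsilon y_j^2\,(1+O(Y^2+|\gamma|^2)).\]
The second coordinate on $U_j$ is $\nu_j\gamma_j=O(Y)$, so Equation \ref{eq:R1} for $U_j$ gives $\gamma=O(Y)$. This proves the formula for $v_j$. Equation \ref{eq:R2} now gives $\nu_jv_j=-\theta_j'\gamma\,(1+O(Y^2))$. Dividing by $\epsilon y_j$ shows that $\nu_jy_j$ is independent of $j$ up to a factor $1+O(Y^2)$.

\medskip
\noindent\textbf{Case 2:} $\gamma=0$.

By Equations \ref{eq:sign} and \ref{eq:rotgens}, the restriction to each $U_j$ satisfies $c=a$. Hence $\nu_jv_j=0$ for each $j$. By Equation \ref{eq:nus}, this forces $v_3=0$, so the restriction to $U_3$ is abelian.

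Let $t_0,t_1,t_2$, and $t_3=t_0$ be the images of the meridians of the upper strands at the ends of the three summands, from left to right. Then $2\cos\gamma_j=\tr(t_j\inv t_{j-1})$. Since $t_2=t_3=t_0$, we get $v_1=v_2$. This number is nonzero, because otherwise all three restrictions would be abelian, and then so would the whole representation. Take $y_1=-y_2=|v_1|^{1/2}$ and $y_3=0$. Then $\nu_jy_j=0$ for each $j$, as required.
\end{proof}

\begin{proposition}\label{prop:odd}
For sufficiently large $n$, the representation $\rho_{\alpha_0}$ of the group of $K_n$ deforms in neither $\SU$ nor $\SLR$. The local type of $K_n$ at $\omega_0$ is then $\{(k,e),(l,-e)\}$ for some sign $e$.
\end{proposition}

\begin{proof}
Choose $n$ so that $C/6\ge2C_0+1$ for $\alpha$ near $\alpha_0$. Suppose that a sequence of irreducible representations into $\Gamma$ converges to $\rho_{\alpha_0}$, and apply Lemma \ref{lem:ys}. Since $y_3=-y_1-y_2$,
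\[y_1^3+y_3^3=-q_1y_2,\qquad y_2^3+y_3^3=-q_2y_1,\]
where $q_1=3y_1^2+3y_1y_2+y_2^2$ and $q_2=y_1^2+3y_1y_2+3y_2^2$. Both $q_1$ and $q_2$ are at least $Y^2/6$. Substituting Equation \ref{eq:nus} into the lemma gives
\begin{align}
\epsilon\kappa\inv F_1y_1&=-Cq_1y_2-G_1y_1^3+O(Y^5),\label{eq:one}\\
\epsilon\kappa\inv F_2y_2&=-Cq_2y_1-G_2y_2^3+O(Y^5).\label{eq:two}
\end{align}
Multiply Equation \ref{eq:one} by $r^2y_2$, multiply Equation \ref{eq:two} by $y_1$, and add. The left sides cancel by Equation \ref{eq:ratio}. Writing $Z=(y_1^2+r^2y_2^2)^{1/2}$, we obtain
\[C(q_1r^2y_2^2+q_2y_1^2)=-G_1r^2y_1^3y_2-G_2y_1y_2^3+O(Y^5Z).\]
The left side is at least $CY^2Z^2/6$. By Equation \ref{eq:ratio}, each of the first two terms on the right has absolute value at most $C_0Y^2Z^2$. So $Y^2Z^2=O(Y^5Z)$, which gives $Z=O(Y^3)$.

In particular, $y_1=O(Y^3)$ and $|y_2|/Y\to1$. Since $F_1\to0$ along the sequence, every term of Equation \ref{eq:one} other than $Cq_1y_2$ is $o(Y^3)$. But $|Cq_1y_2|\ge Y^2|y_2|$, which is a contradiction. This proves the first claim.

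By Lemma \ref{lem:module}, replacing $U_3$ by $[0]$ does not change the exponents of $K_n$. Up to orientation, the resulting knot is $\num(U_1)\#\num(U_2)$. By the same lemma, each of these two summands has a single exponent, so the exponents are $k$ and $l$. By the first claim and Theorem \ref{thm:jump}, the signature of $K_n$ does not jump at $\omega_0$. Equation \ref{eq:jump} then shows that the two signs are opposite.
\end{proof}

\subsection{The General Case}

\begin{theorem}\label{thm:main}
Suppose that $e^{2i\alpha_0}$ is a root of $\Delta_K$ at which $\sigma_K$ does not jump. Then there is a knot $K'$, with the same Alexander polynomial as $K$ and the same local type at $e^{2i\alpha_0}$, for which $\rho_{\alpha_0}$ deforms in neither $\SU$ nor $\SLR$.
\end{theorem}

\begin{proof}
Let $\{(k_j,e_j)\}$ be the local type of $K$. Since $\nabla_K(0)=1$, we can write $\nabla_K=p^{\sum k_j}q$ in $\Z[x]$, where $p$ is irreducible, $p(0)=q(0)=1$, $p(x_0)=0$, and $q(x_0)\ne0$. The knot $\num(A(q))$ has Conway polynomial $q$ and empty local type at $\omega_0$. Since $F_{A(q)}(x_0)\ne0$, Corollary \ref{cor:closure} shows that $\rho_{\alpha_0}$ does not deform for this knot.

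For each even exponent, take the knot given by Proposition \ref{prop:even}. By Equation \ref{eq:jump}, the odd exponents can be grouped into pairs with opposite signs. For each pair, take the knot given by Proposition \ref{prop:odd}. Mirror any of these knots whose signs differ from the prescribed ones, and let $K'$ be the connected sum of all of them with $\num(A(q))$. Then $K'$ has the required Alexander polynomial and local type, and Lemma \ref{lem:connsum} finishes the proof.
\end{proof}

\begin{corollary}\label{cor:poly}
Every Alexander polynomial of a knot is realized by a knot with the following property: at each root $e^{2i\alpha}$ of odd multiplicity $\rho_\alpha$ deforms in both $\SU$ and $\SLR$, and at each root $e^{2i\alpha}$ of even multiplicity it deforms in neither.
\end{corollary}

\begin{proof}
Factor the Conway polynomial as $\prod p_j^{n_j}$, where the $p_j\in\Z[x]$ are distinct and irreducible with $p_j(0)=1$. Take the connected sum of the knots of Proposition \ref{prop:even} for the even $n_j$ and the knots $\num(A(p_j^{n_j}))$ for the odd $n_j$. At a root of odd multiplicity, Equation \ref{eq:jump} gives a nonzero jump, and Theorem \ref{thm:jump} applies.

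A root of even multiplicity belongs to exactly one summand, and Proposition \ref{prop:even} applies to that summand. For every other summand, $H(\alpha)$ is invertible at the root. The equation $E(\alpha,w)=0$ in Step 1 of the proof of Theorem \ref{thm:jump} then has no nearby solutions with $w\ne0$, so there are no deformations. Lemma \ref{lem:connsum} finishes the proof.
\end{proof}

\begin{remark}
The knot $K'$ in Theorem \ref{thm:main} is a connected sum of arborescent knots. We do not claim that it can be chosen to be S-equivalent to $K$.
\end{remark}

\subsection{Computations}

For a rational tangle, Proposition \ref{prop:calculus} reduces the computation of $F$ and $G$ to a recursion along a continued fraction. This gives a counterexample to Conjecture \ref{con:FK} which does not use the shearing tangles.

\begin{theorem}\label{thm:twobridge}
The two-bridge knot with fraction $5041/858$ has Alexander polynomial $(18t-35+18t\inv)^2$. Its roots are the numbers $e^{2i\alpha}$ with $\sin^2\alpha=1/72$, and the corresponding representations $\rho_\alpha$ do not deform in $\SU$.
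\end{theorem}

\begin{proof}
Let
\[T_1=\rot[-1],\quad T_2=\rot([-27]+T_1),\quad T_3=\rot([4]+T_2),\quad T=[3]+T_3.\]
Up to mirror image, $T$ is the rational tangle with slope
\[6-\cfrac1{8-\cfrac1{-54-\cfrac1{-2}}}=\frac{5041}{858}.\]
By Equation \ref{eq:conway}, its Conway pair is $\big((1+18x)^2,\ 3z(1+36x)\big)$. This gives the Alexander polynomial of $\num(T)$, and it shows that $T$ is regular at the root $x_0=-1/18$. Equation \ref{eq:rule} gives the following values at $x_0$.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|cccc}
&T_1&T_2&T_3&T\\\hline
F&18&2&-3&0\\
G&342&58/3&1/3&1/3
\end{array}
\]
Furthermore,
\[F_T=\frac{(1+18x)^2}{3x(1+36x)}\]
is nonnegative near $x_0$, since its denominator equals $1/6$ there. Therefore $\nu_T=F_T+\kappa G_Tv+O(v^2)$ is positive at all real points near $(\alpha_0,0)$ with $v>0$. By Corollary \ref{cor:closure}, $\rho_{\alpha_0}$ does not deform in $\SU$.
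\end{proof}

The Alexander polynomial of this knot is not monic, so it is not a torus knot, and hence it is hyperbolic \cite{Menasco}. Thus Conjecture \ref{con:FK} fails even for hyperbolic alternating knots.

\end{document}
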